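\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\Com}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Final states of the sine-Gordon kink]{On the final states of the sine-Gordon kink and soliton resolution in the energy space}
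\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The kink of the sine-Gordon (SG) equation is orbitally stable in $H^1\times L^2$, but wobbling kinks prevent it from being asymptotically stable there. Convergence to a kink has been obtained for perturbations with weighted decay and, by Alejo, Mu\~noz and Palacios, on a manifold of infinite codimension provided that the shift stays bounded.

\smallskip

We determine the final state of \emph{every} small $H^1\times L^2$ perturbation. The solution converges locally in energy, with no modulation, to an exact solution made of one kink and at most countably many breathers of the same speed. A spectral condition is necessary and sufficient for this limit to be a kink. It holds on a dense $G_\delta$ set of data and fails on a dense set. The proof goes through a soliton resolution theorem, in the uniformly local energy norm, for all finite energy solutions of SG, with no hypothesis of size, decay, parity or spectral type. An example shows that the remainder need not be asymptotic to a free wave in the global energy norm, even after a phase correction.
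\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main results}

This paper deals with real-valued solutions of the sine-Gordon (SG) equation
\be\label{sg}
\phi_{tt}-\phi_{xx}+\sin\phi=0,\qquad (t,x)\in\R^2.
\ee
A \emph{state} is a pair $\vec\phi=(\phi,\phi_t)\in (H^1_{loc}\times L^2)(\R)$ with finite energy
\[
E[\vec\phi]:=\int_\R\Big(\frac12\phi_x^2+\frac12\phi_t^2+1-\cos\phi\Big)dx .
\]
For a state, the limits $\phi(\pm\infty)$ belong to $2\pi\mathbb Z$, and $|\phi-\phi(-\infty)|\lesssim 1+E[\vec\phi]$. A state is \emph{normalized} if $\phi(-\infty)=0$, and it is a \emph{vacuum} if its energy is zero. Each state generates a unique global solution with $\vec\phi(t)-\vec\phi(0)\in C(\R;H^1\times L^2)$. The flow conserves energy, preserves smoothness, has finite speed of propagation, and is continuous under $H^1\times L^2$ perturbations; see e.g. \cite{DG,MP}. All solutions below are of this kind.

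\medskip

The \emph{kink} is the static solution $Q(x):=4\arctan e^x$. Boosts and translations give the family
\[
Q(t,x;\beta,\rho):=Q\big(\ga(x-\beta t-\rho)\big),\qquad \beta\in(-1,1),\quad\rho\in\R,\quad \ga=(1-\beta^2)^{-1/2}.
\]
Henry, Perez and Wreszinski \cite{HPW} proved orbital stability: if $\eta:=\|\vec\phi(0)-(Q,0)\|_{H^1\times L^2}$ is small, there is a shift $\rho(t)$ such that
\be\label{orbital}
\sup_{t\in\R}\|\vec\phi(t)-(Q,0)(\cdot-\rho(t))\|_{H^1\times L^2}\le C_0\eta .
\ee
See also \cite{HW} for a proof by B\"acklund transformations.

\medskip

Alejo, Mu\~noz and Palacios \cite{AMP} asked which final states are compatible with \eqref{orbital}. They constructed a manifold $\mathcal M_{\eta,0}$ of infinite codimension, made of data of the form ($Q+{}$odd, even) with zero momentum, on which an alternative holds. Either $\rho(t)$ converges and the solution tends locally to a kink, or $|\rho(t_n)|\to\infty$ along a sequence of times. Our main result answers their question for all data. In short, it reads as follows.

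\begin{thm}\label{MT1}
Let $\|\vec\phi(0)-(Q,0)\|_{H^1\times L^2}$ be small. There are a speed $\beta$ and an exact solution $W$ of \eqref{sg}, made of one kink and at most countably many breathers, all of speed $\beta$, such that
\be\label{conv}
\lim_{t\to+\infty}\|\vec\phi(t)-\vec W(t)\|_{(H^1\times L^2)(\beta t+I)}=0\qquad\text{for every bounded interval }I.
\ee
The data for which $W$ is a kink are characterized by an explicit spectral condition. They contain a dense $G_\delta$ subset of a neighborhood of $(Q,0)$, and their complement is dense as well.
\end{thm}

The full statement is Theorem \ref{MT1b}. It also shows that $\rho(t)-\beta t$ is always bounded, so the second case of the alternative in \cite{AMP} never occurs.

\subsection{Wobbling kinks and clusters}
The limit $W$ cannot always be a kink. A kink and a breather of the same speed form a \emph{wobbling kink} \cite{Segur}, which is periodic in its rest frame and can be arbitrarily close to $Q$ in $H^1\times L^2$; see \cite{KMM,AMP}. Finite energy leaves room for infinitely many breathers of the same speed. We call \emph{cluster} a finite or infinite multi-soliton whose components have distinct eigenvalues and a common speed (Definition \ref{defcluster}).

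Theorem \ref{MT1} follows from a result in which the kink plays no special role. Set
\[
\|\vec u\|_{\ul}:=\sup_{\xi\in\R}\|\vec u\|_{(H^1\times L^2)(\xi,\xi+1)},\qquad\text{so that}\quad \|u\|_{L^\infty}\lesssim\|\vec u\|_{\ul}.
\]

\begin{thm}\label{MT2}
Every normalized finite energy solution of \eqref{sg} is the sum of a uniformly convergent series of clusters, traveling along distinct curves $x=vt+\ell\log t$, and of a remainder that tends to zero in $\|\cdot\|_{\ul}$ as $t\to+\infty$.
\end{thm}

The curves and the clusters are computed from the initial data; see Theorem \ref{MT2b}. One may hope that the remainder is, in addition, a free wave with a corrected phase, up to an error that vanishes in $H^1\times L^2$. This is false, even for small data.

\begin{prop}\label{slow}
There are nonzero solutions of arbitrarily small energy such that, as $t\to+\infty$, $\|\vec\phi(t)\|_{\ul}\to0$ and, for every $v>0$, the energy in $\{|x|>vt\}$ tends to zero.
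\end{prop}

Indeed, for a free Klein--Gordon wave, the energy left in $\{|x|<vt\}$ at large times tends to zero with $v$. The same holds for any profile with energy density at most $t^{-1}A(x/t)$, $A\in L^1$, whatever its phase. We claim no profile and no rate of decay for the remainder.

\medskip

Let us compare these results with earlier work. The closest is that of Chen, Liu and Lu \cite{CLL}. By nonlinear steepest descent, they proved soliton resolution for generic data in the weighted space $H^{2,s}\times H^{1,s}$, $s>\frac12$, and noted that their computations allow wobbling kinks. They also proved local asymptotic stability under perturbations in $H^{1,s}\times L^{2,s}$, $s>\frac12$, and its failure for $s<\frac12$. Koch and Yu \cite{KY} obtained uniform convergence to a modulated kink in the latter class, using B\"acklund transformations. Without inverse scattering, L\"uhrmann and Schlag \cite{LS} treated odd weighted perturbations, and Chen and L\"uhrmann \cite{CL} general weighted ones. These papers also describe the radiation of sufficiently localized data, which we do not do. Without weights, the results known to us are \cite{AMP} and the local decay of small odd solutions, due to Kowalczyk, Martel and Mu\~noz \cite{KMM2}.

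For other integrable models, soliton resolution has recently been derived from explicit solution formulas. See Gassot, G\'erard and Miller \cite{GGM} and Gassot and G\'erard \cite{GG} for Benjamin--Ono, and G\'erard and Lenzmann \cite{GL} for half-wave maps. Modified scattering for defocusing NLS with $L^2$ data is studied by X. Chen \cite{XC}.

\medskip

Our proof uses neither Riemann--Hilbert asymptotics nor virial estimates. The reciprocal $a$ of the transmission coefficient is a conserved, bounded holomorphic function. In the energy space it may have infinitely many zeros, multiple zeros and a singular inner factor. Along a sequence of space-time translates it splits as $a=c_-a_*c_+$, where $a_*$ belongs to the local limit, and $c_-$ and $c_+$ record what escapes to the left and to the right. We identify the three factors by means of the maximum principle and one algebraic identity, \eqref{key}.

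Several ideas have antecedents. That limit points should be reflectionless is the theme of Remling's theorem on shifts \cite{Rem}; see \cite{Kot,Rem2} for a related result and a related question on integrable flows. The use of $a$ to control rough solutions is central in \cite{KVZ,KT}, and inner factors for square summable potentials appear in \cite{Tsai}. The logarithmic splitting of multiple poles is classical for exact solutions \cite{TW}. Proposition \ref{slow} is modeled on the rogue waves of infinite order of NLS \cite{BLM,BM}; see also \cite{RW}.

\subsection*{Organization of this article}
Section \ref{S2} develops the direct scattering theory that we need. Section \ref{S3} studies clusters and gives the precise form of Theorem \ref{MT2}, which is proved in Sections \ref{S4}--\ref{S6}. Section \ref{S7} contains the precise form and the proof of Theorem \ref{MT1}. Proposition \ref{slow} is proved in Appendix \ref{AppA}.

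\section{The Lax pair in the energy space}\label{S2}

\subsection{Bounded holomorphic functions}
We recall the canonical factorization \cite[Chapters 5 and 6]{RR}. If $f\not\equiv0$ is holomorphic in the upper half-plane $\Com_+$, $|f|\le1$, and $\la_j$ are its zeros with multiplicity, then
\be\label{fact}
-\log|f(\la)|=\sum_j\log\Big|\frac{\la-\bar\la_j}{\la-\la_j}\Big|+\int_\R\frac{\ima\la}{|\la-s|^2}\,d\mu_f(s)+\tau_\infty\ima\la
\ee
for a unique measure $\mu_f\ge0$ and a unique $\tau_\infty\ge0$. Both are additive under products, and
\[
\tau_\infty=-\limsup_{\ka\to+\infty}\ka^{-1}\log|f(i\ka)|,\qquad \mu_f(\{0\})=-\limsup_{\ka\to0^+}\ka\log|f(i\ka)|.
\]
We refer to $\mu_f$ as the \emph{mass} of $f$. A consequence is the Phragm\'en--Lindel\"of principle: if $F$ is holomorphic and $|F|\le M$ on $\{\ima z>h\}$, then on this half-plane
\be\label{PL}
F(i\ka)=O(e^{-\tau\ka})\ \text{ as }\ka\to+\infty\quad\Longrightarrow\quad |F(z)|\le Me^{-\tau(\ima z-h)}.
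\ee

Let $\cS$ be the class of holomorphic $f$ on $\Com_+$ that satisfy $|f|\le1$, are real on $i\R_+$, and have
\[
\cE(f):=\lim_{\ka\to+\infty}4\ka\,(1-f(i\ka))<\infty .
\]
Clearly $\cE(fg)=\cE(f)+\cE(g)$. An element of $\cS$ has $\tau_\infty=0$ and is determined by its zeros and its mass, which are symmetric under $\la\mapsto-\bar\la$. It is a \emph{Blaschke product} if $\mu_f=0$. Multiplying \eqref{fact} at $\la=i\ka$ by $4\ka$, we get
\be\label{zeros}
8\sum_j\ima\la_j\le\cE(f),\quad\text{with equality for Blaschke products with bounded zeros.}
\ee
If $|f|<1$ and $f$ is real on $i\R_+$, the Herglotz representation of $\frac{1+f}{1-f}$ shows that $8\ka\frac{1-f(i\ka)}{1+f(i\ka)}$ is nondecreasing in $\ka$. Therefore
\be\label{julia}
0\le4\ka\,(1-f(i\ka))\le\cE(f)\qquad\text{for all }\ka>0,\ f\in\cS.
\ee
For the same reason, if $f_n\in\cS$, $f_n\to f$ pointwise and $\cE(f_n)$ is bounded, then $f\in\cS$ and $\cE(f)\le\liminf\cE(f_n)$.

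\subsection{Transfer matrices and Jost functions}
We use the Lax pair $\psi_x=U\psi$, $\psi_t=V\psi$ of SG \cite{AKNS,FT}, in the gauge of \cite{Kaup}. With $p:=\phi_x-\phi_t$,
\[
U:=-\frac{i\la}4N(0)+\frac p4J+\frac i{4\la}N(\phi),\qquad V:=\frac{i\la}4N(0)-\frac p4J+\frac i{4\la}N(\phi),
\]
\[
N(\phi):=\begin{pmatrix}\cos\phi&\sin\phi\\ \sin\phi&-\cos\phi\end{pmatrix},\qquad J:=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Vectors carry the Euclidean norm and matrices the operator norm. Put $k:=\frac14(\la-\la^{-1})$ and
\be\label{theta}
\theta(t,x,\la):=\frac14\Big(\la(x-t)-\frac{x+t}\la\Big),\qquad\text{so that}\quad \ima\theta=\frac{\ima\la}4\Big(x-t+\frac{x+t}{|\la|^2}\Big).
\ee

\begin{lem}[Transfer matrices]\label{transfer}
For every solution and all $P,P'\in\R^2$, the propagator $T(P,P')$ of the Lax pair from $P'$ to $P$ is well defined. It has determinant one, is holomorphic in $\la\ne0$, and depends continuously on the data. If $P-P'=(t,x)$ and $\la\in\Com_+$, then
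\be\label{Tbound}
\|T(P,P')\|\le\exp\Big(\frac{\ima\la}4\Big(|x-t|+\frac{|x+t|}{|\la|^2}\Big)\Big).
\ee
\end{lem}

\begin{proof}
For a smooth solution, $U_t-V_x+[U,V]=\frac14(\phi_{xx}-\phi_{tt}-\sin\phi)J=0$, so the propagator does not depend on the path. The Hermitian parts of $U-V$ and $U+V$ have norms $\frac12\ima\la$ and $\frac12|\la|^{-2}\ima\la$. Joining $P'$ to $P$ by two characteristic segments gives \eqref{Tbound}.

One can also join $P'$ to $P$ by a horizontal segment and a segment of direction $(1,1)$. The coefficient $U$ is in $L^2$ on the first, and $U+V=\frac i{2\la}N(\phi)$ is continuous on the second. Both depend continuously on the data in $H^1\times L^2$. The general case follows by approximation.
\end{proof}

For a single state, we write $T(x,\xi)$ for the propagator of $\psi_x=U\psi$. We denote by $E(I)$ the energy in an interval $I$. Then $E=\frac12(E_1+E_2)$, where
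\[
E_1(I):=\int_I\Big(\frac12(\phi_x-\phi_t)^2+1-\cos\phi\Big),\qquad E_2(I):=\int_I\Big(\frac12(\phi_x+\phi_t)^2+1-\cos\phi\Big).
\]

\begin{lem}[Jost functions]\label{jost}
Let $\vec\phi$ be a state and $\la\in\Com_+$.
\begin{enumerate}
\item[(a)] There are solutions $e^{\pm ikx}m_\pm(x,\la)$ of $\psi_x=U\psi$, holomorphic in $\la$, with $0<|m_\pm|\le1$ and
\be\label{tails}
|m_-(x)-e_1|\le C_\la E((-\infty,x))^{1/2},\qquad |m_+(x)-e_2|\le C_\la E((x,\infty))^{1/2},
\ee
where $C_\la$ is locally bounded. If $e^{\pm ikx}m$ is a solution and $m$ is bounded, then $m$ is a multiple of $m_\pm$. The function
\[
a(\la):=\det(m_-,m_+)=\lim_{x\to+\infty}m_{-,1}(x)
\]
does not depend on $x$. Both $m_\pm(x)$ and $a$ are continuous under $H^1\times L^2$ perturbations, locally uniformly in $\la$.

\item[(b)] The functions $a$, $m_{-,1}(x)$ and $m_{+,2}(x)$ belong to $\cS$, and
\[
\cE(a)=E_1(\R),\qquad \cE(m_{-,1}(x))=E_1((-\infty,x)),\qquad \cE(m_{+,2}(x))=E_1((x,\infty)).
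\]
Moreover, $\ka\, m_{-,2}(\cdot,i\ka)$ and $\ka\, m_{+,1}(\cdot,i\ka)$ tend to $p/2$ in $L^2$ as $\ka\to+\infty$.

\item[(c)] Let hats refer to the \emph{dual state} $(-\phi,\phi_t)$, and let $\epsilon_\pm:=\cos(\phi(\pm\infty)/2)$. Then
\[
\hat m_\pm(x,-1/\la)=\epsilon_\pm e^{-\phi J/2}m_\pm(x,\la),\qquad \hat a(-1/\la)=\epsilon_+\epsilon_-a(\la).
\]
In particular, $\cE(\hat a)=E_2(\R)$ and $\mu_a(\{0\})=0$.

\item[(d)] Along a solution, $a$ is conserved. Write $m_\pm(P)$, $P=(t,x)$, for the Jost functions of $\vec\phi(t)$ at $x$, and let $\vartheta:=\theta(P-P',\la)$. Then $m_\pm(P)=e^{\mp i\vartheta}T(P,P')m_\pm(P')$, and for all $w\in\Com^2$,
\be\label{key}
a\,e^{i\vartheta}\,T(P,P')w=\det\big(w,m_+(P')\big)\,m_-(P)-e^{2i\vartheta}\det\big(w,m_-(P')\big)\,m_+(P).
\ee
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{Tbound}, $M(x,\xi):=e^{ik(x-\xi)}T(x,\xi)$ is a contraction for $x\ge\xi$. The vector $m=M(\cdot,\xi)e_1$ solves
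\be\label{system}
m_1'=d\,m_1+q_-m_2,\qquad m_2'=2ik\,m_2-d\,m_2+q_+m_1,
\ee
where $d:=\frac{i}{4\la}(\cos\phi-1)$ and $q_\pm:=\pm\frac p4+\frac i{4\la}\sin\phi$. On $I=(\xi,x)$ we have
\[
\|d\|_{L^1}+\|d\|_{L^2}^2+\|q_\pm\|_{L^2}^2\le C_\la E(I).
\]
Since $|m|\le1$ and $\ima k>0$, the second equation and Young's inequality give $\|m_2\|_{L^2\cap L^\infty(I)}\le C_\la E(I)^{1/2}$. The first equation then gives $|m_1-1|\le\min(2,C_\la E(I))$. Hence
\[
|M(x,\xi)e_1-e_1|\le C_\la E((\xi,x))^{1/2}.
\]
For $\xi'<\xi$ we have $|M(x,\xi')e_1-M(x,\xi)e_1|\le|M(\xi,\xi')e_1-e_1|$. Thus $m_-(x):=\lim_{\xi\to-\infty}M(x,\xi)e_1$ exists, at a rate controlled by the tail of the energy. This proves the claims on $m_-$, including continuity. The construction of $m_+$ is symmetric. Wronskians of solutions are constant, and they vanish if both solutions decay at the same end. This gives the remaining assertions.

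\smallskip
(b) For $\la=i\ka$ the system \eqref{system} is real, and $2ik=-\omega$ with $\omega:=\frac12(\ka+\ka^{-1})$. For $m=m_-$,
\[
m_2=\big(e^{-\omega x}\mathbf 1_{x>0}\big)*(q_+m_1-d\,m_2).
\]
As above, $\|m_2\|_{L^2}+\|m_1-1\|_{L^\infty}=O(\ka^{-1})$. So $q_+m_1-d\,m_2\to p/4$ in $L^2$, and $\ka m_2\to p/2$ in $L^2$. Therefore, for $x\le+\infty$,
\[
4\ka(1-m_1(x))=\int_{-\infty}^x\big((1-\cos\phi)m_1-4q_-\ka m_2\big)\longrightarrow\int_{-\infty}^x\Big(1-\cos\phi+\frac{p^2}2\Big).
\]
The computation for $m_+$ is the same.

\smallskip
(c) The rotation $G=e^{\phi J/2}$ satisfies $G^{-1}N(\chi)G=N(\chi-\phi)$. Hence
\[
G^{-1}UG-G^{-1}G_x=-\frac{i\la}4N(-\phi)-\frac{\phi_x+\phi_t}4J+\frac i{4\la}N(0),
\]
which is the matrix $U$ of the dual state at $-1/\la$. Since $k(-1/\la)=k(\la)$ and $G(\pm\infty)=\epsilon_\pm \mathrm{Id}$, the formulas follow. They imply $|a(i\ka)|\to1$ as $\ka\to0$, so there is no mass at $0$.

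\smallskip
(d) Suppose first that the data are vacua near $\pm\infty$. In a vacuum region, $e^{-i\theta}e_1$ and $e^{i\theta}e_2$ solve the Lax pair, so the formula for $m_\pm(P)$ follows from finite speed of propagation. It extends to all data by continuity, and it implies that $a$ is conserved. Finally, Cramer's rule at $P'$ reads $aw=\det(w,m_+)m_--\det(w,m_-)m_+$. Applying $e^{i\vartheta}T(P,P')$ gives \eqref{key}.
\end{proof}

By (b), a state is a vacuum if and only if $a\equiv1$. The zeros of $a$ are called \emph{eigenvalues}. At an eigenvalue $\la$, the \emph{norming constant} $b(\la)\ne0$ is defined by
\[
m_-(0,\la)=b(\la)\,m_+(0,\la).
\]
For a solution, $b$ refers to time zero. By (d), the state $\vec\phi(t,x+\cdot)$ has norming constants $b(\la)e^{2i\theta(t,x,\la)}$.

\subsection{Weak limits}

\begin{lem}[Splitting of $a$]\label{split}
Let $\vec\phi_n$ be states with $E[\vec\phi_n]$ and $\phi_n(0)$ bounded. Along a subsequence, $\vec\phi_n$ converges weakly in $H^1_{loc}\times L^2$ to a state $\vec\phi_*$, and there are $c_\pm\in\cS$ such that, locally uniformly in $\Com_+$ and for every $x$,
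\be\label{cpm}
m_\pm^n(x)\to c_\pm\, m^*_\pm(x),\qquad a_n\to c_-\,a_*\,c_+.
\ee
If $a_n$ does not depend on $n$, the convergence of $\vec\phi_n$ is strong in $H^1_{loc}\times L^2_{loc}$. If in addition $c_+\equiv1$, then $\lim_{R\to\infty}\limsup_nE^n((R,\infty))=0$, and likewise on the left if $c_-\equiv1$.
\end{lem}

\begin{proof}
Extract a weak limit $\vec\phi_*$, which has finite energy. By Gronwall's lemma and the Arzel\`a--Ascoli theorem, $T_n(x,\xi)\to T_*(x,\xi)$. By Montel's theorem we may assume that $m^n_\pm(0)$ converges, and then so does $m^n_\pm(x)$ for every $x$. The limits are bounded by $1$, so by Lemma \ref{jost}(a) they equal $c_\pm m_\pm^*$ for some scalars $c_\pm(\la)$. This gives \eqref{cpm}.

After a diagonal extraction, the following limits exist, with $R$ an integer:
\[
A_\pm:=\lim_{R\to\infty}\lim_nE_1^n(\{\pm x>R\}),\qquad A_0:=\lim_{R\to\infty}\lim_nE_1^n((-R,R)).
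\]
We have $c_-=\lim_R\lim_nm^n_{-,1}(-R)$ and $c_+=\lim_R\lim_nm^n_{+,2}(R)$. Lemma \ref{jost}(b) and lower semicontinuity show that $c_\pm\in\cS$ and
\be\label{three}
\cE(c_-)\le A_-,\qquad \cE(c_+)\le A_+,\qquad\cE(a_*)=E_1^*(\R)\le A_0 .
\ee
If $a_n=a$ for all $n$, then $A_-+A_0+A_+=\cE(a)=\cE(c_-)+\cE(a_*)+\cE(c_+)$, so equality holds throughout \eqref{three}. The defect $\lim_nE_1^n((-R,R))-E_1^*((-R,R))$ is then nonnegative, nondecreasing in $R$, and tends to zero. So it vanishes, and $p_n\to p_*$ in $L^2_{loc}$. Also, $c_\pm\equiv1$ implies $A_\pm=0$.

The same argument applies to the dual states, for which $|\hat c_\pm(-1/\la)|=|c_\pm(\la)|$. It gives the corresponding conclusions for $\phi_x+\phi_t$ and $E_2$.
\end{proof}

\section{Clusters: Theorem \ref{MT2} revisited}\label{S3}

\subsection{Definition and properties}
For a speed $v\in(-1,1)$, set
\[
r=r(v):=\Big(\frac{1+v}{1-v}\Big)^{1/2},\qquad\ga=(1-v^2)^{-1/2}=\frac{r+r^{-1}}2,\qquad\Gamma_v:=\{re^{i\al}:0<\al<\pi\}.
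\]
In the boosted variables $\tilde t:=\ga(t-vx)$ and $\tilde x:=\ga(x-vt)$ we have $\theta(t,x,\la)=\theta(\tilde t,\tilde x,\la/r)$. In particular,
\be\label{oncircle}
e^{2i\theta(t,x,\la)}=\exp\big(-\tilde x\sin\al-i\tilde t\cos\al\big)\qquad\text{for }\la=re^{i\al}\in\Gamma_v .
\ee

\begin{defn}[Clusters]\label{defcluster}
A cluster of speed $v$ is a normalized state $\vec\Sigma$, or the solution it generates, for which $a$ is a Blaschke product whose zeros are simple and lie on $\Gamma_v$. Its \emph{data} are the set $Z$ of these zeros and the norming constants $b:Z\to\Com\setminus\{0\}$.
\end{defn}

We use the classical existence of multi-solitons \cite[Part II, Chapter II]{FT} in the following form. If $Z\subset\Gamma_v$ is finite and invariant under $\la\mapsto-\bar\la$, and $b(-\bar\la)=\overline{b(\la)}\ne0$, then there is a cluster with data $(Z,b)$. The point $ir$ gives a kink or an antikink, a pair $\{\la,-\bar\la\}$ gives a breather, and the three points together give a wobbling kink or antikink. The empty set gives zero.

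\begin{lem}[Properties of clusters]\label{clusters}
Let $\vec\Sigma$ be a cluster of speed $v$ with data $(Z,b)$.
\begin{enumerate}
\item[(a)] $E_1=8\sum_Z\ima\la$ and $E_2=8\sum_Z\ima(-1/\la)$. Hence $E[\vec\Sigma]=8\ga\sum_Z\sin\al$.
\item[(b)] $\vec\Sigma$ is determined by its data.
\item[(c)] $|\Sigma|+|\Sigma_x|+|\Sigma_t|\le CE[\vec\Sigma]$ a.e. at every time, with $C$ an absolute constant.
\item[(d)] Let $\vec\Sigma_n$ be clusters with data $(Z_n,b_n)$, where $Z_n\subset Z_{n+1}$, $\bigcup Z_n=Z$, and $b_n\to b$ pointwise. Then $\vec\Sigma_n-\vec\Sigma\to0$ in $H^1\times L^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{zeros} and Lemma \ref{jost}(b),(c). For the other parts, fix $x$ and consider the matrix $\mathbf m:=(m_-,m_+)$. At a.e. real $\la$, its boundary value has columns of norm at most $1$ and determinant of modulus $1$, so it is unitary. Hence $\|\mathbf m\|\le1$ on $\Com_+$.

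\smallskip
(b) Let $\mathbf n$ be the matrix of another cluster with the same data. At each point of $Z$, the matrices $\mathbf m$ and $\mathbf n$ have the same kernel, so $\mathbf m\operatorname{adj}\mathbf n$ vanishes there. Division by a Blaschke product preserves boundedness. Thus $Y:=\mathbf m\mathbf n^{-1}$ is bounded and holomorphic with unitary boundary values, and $\|Y\|\le1$. Since $\det Y=1$, $Y$ is unitary everywhere, and therefore constant. Letting $\la=i\ka\to i\infty$ gives $Y=\mathrm{Id}$. So the two clusters have the same $U$, and they coincide because they are normalized.

\smallskip
(c) At $\la=i\ka$, testing $\|\mathbf m\|\le1$ on the vectors $(1,\pm1)$ gives
\[
|m_{-,2}+m_{+,1}|\le(1-m_{-,1})+(1-m_{+,2}).
\]
Multiply by $\ka$ and use Lemma \ref{jost}(b) to obtain $|\Sigma_x-\Sigma_t|\le E_1/4$ a.e. The dual state is a cluster, so also $|\Sigma_x+\Sigma_t|\le E_2/4$. These bounds hold at all times. For a fixed $\zeta\in C_c^\infty(\R^2)$ of integral one, \eqref{sg} yields
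\[
\sin\Sigma=(\sin\Sigma-\zeta*\sin\Sigma)+\zeta_x*\Sigma_x-\zeta_t*\Sigma_t=O(E).
\]
If $E$ is small, continuity and $\Sigma(t,-\infty)=0$ give $|\Sigma|\lesssim E$. Otherwise we use $|\Sigma|\lesssim1+E$.

\smallskip
(d) Apply Lemma \ref{split} to any subsequence. Then $c_-a_*c_+$ is the Blaschke product with simple zeros $Z$, and $c_-m_-^*(0)=b\,c_+m_+^*(0)$ on $Z$. A zero of one of $c_\pm$ would thus be a zero of both, which is impossible. Since they have no mass, $c_\pm\equiv1$. So $\vec\Sigma_*$ is, up to a vacuum, the cluster with data $(Z,b)$.

By (a), the energies converge. Hence $\Sigma_{n,x}$, $\Sigma_{n,t}$ and $\sin(\Sigma_n/2)$ converge strongly in $L^2$. In particular the tails of the energy are uniformly small, so $\Sigma_n(\pm\infty)=\Sigma_*(\pm\infty)$ for large $n$. The conclusion follows.
\end{proof}

\begin{rem}[Infinite clusters]\label{almost}
By (d), every cluster is an $H^1\times L^2$ limit of classical multi-solitons of one speed. By \eqref{oncircle}, the state $\vec\Sigma(t,vt+\cdot)$ has norming constants $b(\la)e^{-it\cos\al/\ga}$, which move along a linear flow on a compact torus. The proof of (d) shows that each limit point of these constants belongs to a cluster, which depends continuously on it. Therefore $t\mapsto\vec\Sigma(t,vt+\cdot)$ is almost periodic and has precompact range. In particular, its energy is uniformly localized.
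\end{rem}

\subsection{Precise statement}
Let $\vec\phi$ be a solution. To an eigenvalue $\la=re^{i\al}\in\Gamma_v$ of order $\nu$, attach the $\nu$ pairs
\be\label{pairs}
(v,\ell),\qquad \ell=\frac{2l+1-\nu}{\ga\sin\al},\qquad l=0,\dots,\nu-1 .
\ee
For $(v,\ell)\in(-1,1)\times\R$, let $Z(v,\ell)$ be the set of eigenvalues to which $(v,\ell)$ is attached. It is empty for all but countably many pairs. Note that $Z(v,0)$ consists of the zeros of \emph{odd} order on $\Gamma_v$.

\begin{thm}[Soliton resolution in the energy space]\label{MT2b}
Let $\vec\phi$ be a normalized finite energy solution of \eqref{sg}. For each $(v,\ell)$ there is a cluster $\vec\Sigma_{v,\ell}$ of speed $v$, with set of eigenvalues $Z(v,\ell)$, such that the following holds. Put
\be\label{Svl}
\vec S_{v,\ell}(t,x):=\vec\Sigma_{v,\ell}\big(t-\ga^2v\ell\log t,\;x-\ga^2\ell\log t\big).
\ee
Then $\sum E[\vec\Sigma_{v,\ell}]\le E[\vec\phi]$, the series $\sum\vec S_{v,\ell}(t)$ converges absolutely in $W^{1,\infty}\times L^\infty$, uniformly for $t\ge1$, and
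\be\label{resolution}
\lim_{t\to+\infty}\Big\|\vec\phi(t)-\sum_{(v,\ell)}\vec S_{v,\ell}(t)\Big\|_{\ul}=0 .
\ee
\end{thm}

\begin{rem}
The term $\vec S_{v,\ell}$ is centered on $x=vt+\ell\log t$, and its norming constants are given by \eqref{finalb}. If all eigenvalues are simple, only $\ell=0$ occurs and each term is an exact solution. The theorem also shows that $\|\vec\phi(t)\|_{\ul}\to0$ if and only if $a$ has no zeros. Negative times are covered by passing to $-\phi(-t,x)$, whose data are the dual state.
\end{rem}

In Sections \ref{S4}--\ref{S6} the solution $\vec\phi$ is fixed. We call $P_n=(t_n,x_n)$ a \emph{limiting sequence of speed} $v\in[-\infty,+\infty]$ if $t_n\to+\infty$, $x_n/t_n\to v$, and the states $\vec\phi(t_n,x_n+\cdot)$ converge as in Lemma \ref{split}. Every sequence with $t_n\to+\infty$ has such a subsequence. Since $a$ is conserved, the convergence to $\vec\phi_*$ is locally strong, and
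\be\label{product}
a=c_-\,a_*\,c_+ .
\ee
Our task is to distribute the zeros and the mass of $a$ among these factors. We treat in turn the region $|\la|\ne r(v)$, the semicircle $\Gamma_v$, and its endpoints.

\section{Proof of Theorem \ref{MT2b}: selection of the speed}\label{S4}

Set $r(v):=0$ for $v\le-1$, and $r(v):=\infty$ for $v\ge1$. The next result says that whatever is slower than the observer escapes to the left, and whatever is faster escapes to the right.

\begin{prop}\label{speed}
Consider a limiting sequence of speed $v$, and let $r=r(v)$. Then $a_*c_+$ has neither zeros nor mass in $\{|\la|<r\}$, and $c_-a_*$ has neither zeros nor mass in $\{|\la|>r\}$. If $|v|\ge1$, then $\vec\phi_*$ is a vacuum.
\end{prop}

\begin{proof}
The function $a$ has countably many zeros, and it has nonzero nontangential limits a.e. Hence, for a.e. $r_0>0$,
\[
\delta:=\inf\{|a(\la)|:\la\in\Com_+,\ |\la|=r_0\}>0 .
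\]
Assume $r>0$, take such an $r_0<r$, and let $D:=\{\la\in\Com_+:|\la|<r_0\}$. Fix $R>0$ and set
\[
P=(t_n,x_n-R),\qquad P'=(0,R),\qquad \vartheta_n:=\theta(P-P',\la),\qquad F_n:=e^{i\vartheta_n}T(P,P').
\]
Write $P-P'=(t,x)$. Since $r_0<r$, both $x+t$ and $x-t+r_0^{-2}(x+t)$ tend to $+\infty$. By \eqref{theta}, for large $n$ we have $\ima\vartheta_n\ge0$ on $D$ and on its boundary arc, and $\ima\vartheta_n\to+\infty$ at each point of $D$.

On the arc, \eqref{key} gives $\|F_n\|\le2/\delta$. On the other hand, \eqref{Tbound} gives $\|F_n\|\le\exp(\frac12|x-t|\ima\la)$. So each $F_n$ is bounded in $D$, and $\limsup\|F_n\|\le1$ at every point of the diameter. Let $\varpi$ be the harmonic measure of the arc in $D$. The maximum principle for $\log\|F_n\|$ yields a bound that does not depend on $n$ or $R$:
\[
\|F_n(\la)\|\le(2/\delta)^{\varpi(\la)},\qquad\la\in D .
\]
Letting $n\to\infty$ in \eqref{key}, we obtain
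\[
|c_-|\,|m_-^*(-R)|\,|m_+((0,R))|\le|a|\,(2/\delta)^{\varpi}\qquad\text{in }D.
\]
Now let $R\to\infty$, use \eqref{tails} and \eqref{product}, and cancel $c_-\not\equiv0$. The result is
\[
|a_*c_+|\ge(\delta/2)^{\varpi}\qquad\text{in }D.
\]
Thus $a_*c_+$ has no zeros in $D$, and $\log|a_*c_+|\to0$ locally uniformly at the interval $(-r_0,r_0)$. By \eqref{fact}, it has no mass on this interval. Let $r_0\uparrow r$.

\smallskip
If $r<\infty$, take instead $r_0>r$, $D=\{\la\in\Com_+:|\la|>r_0\}$, $P=(t_n,x_n+R)$, $P'=(0,-R)$, and $F_n=e^{-i\vartheta_n}T(P,P')$. Now $x-t$ and $x-t+r_0^{-2}(x+t)$ tend to $-\infty$. Hence $\ima\vartheta_n\le0$ for large $n$, $\ima\vartheta_n\to-\infty$ in $D$, and $\|F_n\|\le\exp(\frac12|x+t||\la|^{-2}\ima\la)$. We multiply \eqref{key} by $e^{-2i\vartheta_n}$, and the same argument gives $|c_-a_*|\ge(\delta/2)^\varpi$.

\smallskip
Finally, if $|v|\ge1$, then $a_*$ has no zeros and no mass outside $\{0\}$. By Lemma \ref{jost}(c), $a_*\equiv1$.
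\end{proof}

\section{Analysis on the critical semicircle}\label{S5}

In this section $P_n$ is a limiting sequence of speed $v\in(-1,1)$. We write $r=r(v)$ and $\theta_n:=\theta(P_n,\cdot)$.

\subsection{A scalar relation}
The change of variable
\[
z:=\frac{r+\la}{r-\la}
\]
preserves $\Com_+$, maps $\Gamma_v$ onto $i\R_+$, and sends $\la=r$ to infinity. For $f$ bounded and holomorphic, regarded as a function of $z$, define its \emph{type}
\[
\tau(f):=-\limsup_{\ka\to+\infty}\ka^{-1}\log|f|_{z=i\ka}\in[0,\infty].
\]
By \eqref{fact} in the variable $z$, the type is additive under products. Since $\ima z=2r\ima\la/|\la-r|^2$, for $f\in\cS$ we have
\be\label{atom}
\mu_f(\{r\})=\mu_f(\{-r\})=2r\,\tau(f).
\ee

\begin{lem}\label{scalar}
There are holomorphic $f_n,g_n$ on $\Com_+$, bounded by $1$, and holomorphic $h_n$ on $\{\la\ne0\}$, such that
\be\label{relation}
f_n-e^{2i\theta_n}g_n=a\,h_n .
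\ee
Moreover, $f_n\to c_-f_*$ and $g_n\to c_+g_*$ locally uniformly, where $f_*,g_*$ are bounded and of type zero. At each eigenvalue of $\vec\phi$ they do not vanish, and at each eigenvalue of $\vec\phi_*$ one has $f_*/g_*=b_*/b$.
\end{lem}

\begin{proof}
We first show that, for any state, the two components of $m_-(0)$ cannot both have type at least $\tau_0>0$. Otherwise, since $e^{ikx}T(x,0)$ is bounded on $\Gamma_v$, we would have $\tau(m_{-,1}(x))\ge\tau_0$ for all $x$. Then $|m_{-,1}(x)|\le e^{-\tau_0\ima z}$, which contradicts \eqref{tails} as $x\to-\infty$. The same holds for $m_+(0)$.

Let $O=(0,0)$, and let $m$ be any of the four functions $m_\pm(O)$, $m_\pm^*(0)$. The vectors $w$ with $\tau(\det(w,m))>0$ form a proper subspace of $\Com^2$. So do those for which $\det(w,m)$ vanishes at a given zero of $a$. Choose a unit vector $w$ outside these countably many subspaces, put $L:=\det(w,\cdot)$, and define
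\[
f_n:=Lm_+(O)\,Lm_-(P_n),\qquad g_n:=Lm_-(O)\,Lm_+(P_n),\qquad h_n:=e^{i\theta_n}L\big(T(P_n,O)w\big).
\]
Then \eqref{relation} follows from \eqref{key}. The other claims hold with $f_*=Lm_+(O)\,Lm_-^*(0)$ and $g_*=Lm_-(O)\,Lm_+^*(0)$.
\end{proof}

\subsection{Zeros on the semicircle}
Near a zero of $a$, the relation \eqref{relation} rescales to the classical Pad\'e problem for the exponential.

\begin{prop}\label{pade}
Let $\la_0\in\Gamma_v$ be a zero of $a$ of order $\nu$. Let $\nu_-,\nu_*,\nu_+$ be its orders for $c_-,a_*,c_+$, and set
\[
X_{l,n}:=|e^{2i\theta_n(\la_0)}|\,t_n^{2l+1-\nu},\qquad 0\le l<\nu .
\]
Then $\nu_*\le1$, $X_{l,n}\to0$ for $l<\nu_-$, and $X_{l,n}\to\infty$ for $l\ge\nu-\nu_+$. If $\nu_*=1$, then $X_{\nu_-,n}$ has a finite positive limit, and
\be\label{bstar}
b_*(\la_0)=(-1)^{\nu_+}\,b(\la_0)\,\frac{c_+^{(\nu_+)}(\la_0)}{c_-^{(\nu_-)}(\la_0)}\,\lim_{n\to\infty}e^{2i\theta_n(\la_0)}(\Lambda t_n)^{\nu_--\nu_+},
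\ee
where $\Lambda:=2i\,\partial_\la\theta(1,v,\la_0)=-\frac i2(1-v)(1-r^2\la_0^{-2})\ne0$.
\end{prop}

\begin{proof}
We use the following fact.
\begin{enumerate}
\item[$(*)$] If $A,B$ are polynomials, not both zero, with $\deg A<d_1$ and $\deg B<d_2$, then $A-e^sB$ vanishes at $s=0$ to order less than $d_1+d_2$.
\end{enumerate}
Indeed, this function is a nonzero solution of $\partial_s^{d_1}(\partial_s-1)^{d_2}F=0$.

By Hurwitz's theorem, near $\la_0$ we can write $f_n=u_nA_n$ and $g_n=w_nB_n$. Here $A_n,B_n$ are monic polynomials of degrees $\nu_-,\nu_+$ whose roots tend to $\la_0$, and $u_n,w_n$ converge uniformly to nonvanishing functions $u,w$. Put $\la=\la_0+s/(\Lambda t_n)$ and
\[
\tilde A_n(s):=u_n(\la_0)A_n(\la),\qquad\tilde B_n(s):=e^{2i\theta_n(\la_0)}w_n(\la_0)B_n(\la).
\]
We have $\theta_n/t_n\to\theta(1,v,\cdot)$. So \eqref{relation} says that $\tilde A_n-K_n\tilde B_n$ vanishes to order at least $\nu$ at $s=0$, where $K_n(s)\to e^s$ locally uniformly. Divide the pair $(\tilde A_n,\tilde B_n)$ by the largest modulus of its coefficients. Every limit point $(A,B)$ is nonzero and satisfies
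\be\label{AB}
\deg A\le\nu_-,\qquad\deg B\le\nu_+,\qquad A-e^sB=O(s^\nu).
\ee
By $(*)$, $\nu\le\nu_-+\nu_++1$. This means $\nu_*\le1$.

\smallskip
\emph{Case $\nu_*=1$.} By $(*)$, the solutions of \eqref{AB} form a space of dimension at most one. Therefore $A-e^sB$ is a nonzero multiple of
\[
\frac1{2\pi i}\oint_{|\zeta|=2}\frac{e^{s\zeta}\,d\zeta}{\zeta^{\nu_-+1}(\zeta-1)^{\nu_++1}}=\Big(\frac{(-1)^{\nu_++1}}{\nu_-!}s^{\nu_-}+\cdots\Big)+e^s\Big(\frac{s^{\nu_+}}{\nu_+!}+\cdots\Big),
\]
where the dots stand for lower powers. Comparing leading coefficients,
\[
\frac{u(\la_0)\,(\Lambda t_n)^{\nu_+-\nu_-}}{w(\la_0)\,e^{2i\theta_n(\la_0)}}\longrightarrow(-1)^{\nu_+}\frac{\nu_+!}{\nu_-!}.
\]
By Lemma \ref{scalar}, at $\la_0$ we have $u/w=(\nu_+!\,c_-^{(\nu_-)}b_*)/(\nu_-!\,c_+^{(\nu_+)}b)$. This proves \eqref{bstar}. Since $2\nu_-+1-\nu=\nu_--\nu_+$ and $X_{l+1,n}=t_n^2X_{l,n}$, the claims on $X_{l,n}$ follow.

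\smallskip
\emph{Case $\nu_*=0$.} Suppose $\nu_-\ge1$. The coefficients of $s^{\nu_-}$ and $s^{\nu_--1}$ in $\tilde A_n$ are $o(t_n^{1-\nu_-})$. The leading coefficient of $\tilde B_n$ has modulus comparable to $X_{\nu_--1,n}\,t_n^{1-\nu_-}$. If $X_{\nu_--1,n}\not\to0$, some limit point has $\deg A<\nu_--1$, and then \eqref{AB} contradicts $(*)$.

Suppose $\nu_+\ge1$. The two top coefficients of $\tilde B_n$ are $o(X_{\nu_-,n}\,t_n^{-\nu_-})$, and the leading coefficient of $\tilde A_n$ has modulus comparable to $t_n^{-\nu_-}$. The same reasoning gives $X_{\nu_-,n}\to\infty$. Monotonicity in $l$ completes the proof.
\end{proof}

\subsection{Mass at the endpoints}
It remains to distribute a possible atom of $\mu_a$ at $\pm r$, where the phase is stationary. Such atoms do occur; see Appendix \ref{AppA}.

\begin{prop}\label{ends}
One has $\tau(a_*)=0$. If $x_n-vt_n=O(\log t_n)$, then $\tau(c_-)=\tau(c_+)=\frac12\tau(a)$.
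\end{prop}

\begin{proof}
We may assume $\tau:=\tau(a)>0$. We work in the variable $z$, and primes denote $z$-derivatives. Constants $C$ do not depend on $n$. In the boosted variables,
\be\label{thetaz}
\theta_n=-\frac{\tilde t_n}2+\frac{\tilde t_n+\tilde x_nz}{1-z^2},\qquad\theta_n'=\frac{2\tilde t_nz+\tilde x_n(1+z^2)}{(1-z^2)^2},
\ee
where $\tilde t_n/t_n\to1/\ga$ and $\tilde x_n/t_n\to0$.

\medskip
\textbf{Step 1.} The half-plane $\{\ima z\ge\frac12\}$ corresponds to a relatively compact subset of $\Com\setminus\{0\}$ in the variable $\la$. So $h_n$ is bounded there, and $H_n:=ah_n$ satisfies $|H_n|\le C_ne^{-\tau\ima z}$. By \eqref{relation},
\[
\mathcal W_n:=f_n'g_n-f_ng_n'-2i\theta_n'f_ng_n=H_n'g_n-H_ng_n'-2i\theta_n'H_ng_n .
\]
We apply Cauchy's estimates on $\{\ima z\ge1\}$. The first expression gives $|\mathcal W_n|\le Ct_n$, and the second gives $|\mathcal W_n|\le C_ne^{-\tau\ima z}$. By \eqref{PL}, the uncontrolled constant $C_n$ can be replaced by $Ct_n$. Consequently
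\be\label{prodbound}
t_n^{-1}|\theta_n'|\,|f_ng_n|\le Ce^{-\tau\ima z}+t_n^{-1},\qquad\ima z\ge1 .
\ee
Letting $n\to\infty$ and using \eqref{thetaz}, we find $|c_-c_+f_*g_*|\le C|z|^3e^{-\tau\ima z}$. Thus $\tau(c_-)+\tau(c_+)\ge\tau$. By \eqref{product}, $\tau(a_*)=0$ and
\be\label{sumtype}
\tau(c_-)+\tau(c_+)=\tau .
\ee

\medskip
\textbf{Step 2.} Assume now that $\tilde x_n=O(\log t_n)$. Write $F^\#(z):=\overline{F(-\bar z)}$, so that $FF^\#=|F|^2$ on $i\R_+$. Define
\[
\Omega_n:=e^{2i\theta_n}\big(e^{2i\theta_n}\big)^\#=\exp\Big(\frac{4i\tilde x_nz}{1-z^2}\Big),\qquad G_n:=f_nf_n^\#-\Omega_n\,g_ng_n^\#.
\]
The function $z/(1-z^2)$ maps $\Com_+$ into itself. So, according to the sign of $\tilde x_n$, either $G_n$ or $G_n/\Omega_n$ is bounded by $2$ on $\Com_+$. For fixed $n$, the functions $\Omega_n^{\pm1}$ are bounded on $i\R_+$, and \eqref{relation} gives
\[
G_n=|f_n|^2-|e^{2i\theta_n}g_n|^2=O(e^{-\tau\ka})\qquad\text{at }z=i\ka,\ \ka\to+\infty.
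\]
By \eqref{PL},
\be\label{diffbound}
|G_n|\le2\max(1,|\Omega_n|)\,e^{-\tau\ima z}\qquad\text{on }\Com_+ .
\ee

Consider the arc $\{|z|=\tau^{-1}\log t_n,\ \ima z\ge1\}$, which is invariant under $z\mapsto-\bar z$. For large $n$, on this arc,
\[
|\Omega_n^{\pm1}|\le C,\qquad t_n^{-1}|\theta_n'|\ge C^{-1}|z|^{-3},\qquad t_n^{-1}\le e^{-\tau\ima z}.
\]
Let $B:=|z|^3e^{-\tau\ima z}$. By \eqref{diffbound} and \eqref{prodbound}, the numbers $f_nf_n^\#$ and $\Omega_ng_ng_n^\#$ have difference $O(B)$ and product $O(B^2)$. So each is $O(B)$. In other words, the holomorphic functions
\[
z^{-3}e^{-i\tau z}f_nf_n^\#\qquad\text{and}\qquad z^{-3}e^{-i\tau z}g_ng_n^\#
\]
are bounded by $C$ on the arc. They are bounded by $e^\tau$ on $\{\ima z=1\}$, and hence uniformly in the region between this line and the arc. Letting $n\to\infty$ at $z=i\ka$, $\ka>1$, we get
\[
|c_-f_*|^2+|c_+g_*|^2\le C\ka^3e^{-\tau\ka}.
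\]
Therefore $\tau(c_\pm)\ge\tau/2$, and \eqref{sumtype} forces equality.
\end{proof}

\section{End of proof of Theorem \ref{MT2b}}\label{S6}

By Propositions \ref{speed}, \ref{pade} and \ref{ends}, and by \eqref{atom}, the limit $\vec\phi_*$ along any limiting sequence is a vacuum plus a cluster. We now show that the cluster seen along a given curve does not depend on the sequence of times.

\begin{prop}\label{curve}
Fix $(v,\ell)\in(-1,1)\times\R$. The factors $c_\pm$ are the same for all limiting sequences with $x_n=vt_n+\ell\log t_n$. There is a cluster $\vec\Sigma_{v,\ell}$ with eigenvalues $Z(v,\ell)$ and norming constants
\be\label{finalb}
b_{v,\ell}(\la_0):=(-1)^{\nu_+}\,\Lambda^{\nu_--\nu_+}\,b(\la_0)\,\frac{c_+^{(\nu_+)}(\la_0)}{c_-^{(\nu_-)}(\la_0)} .
\ee
Along every such sequence, $\vec S_{v,\ell}(t_n,x_n+\cdot)$ converges to $\vec\phi_*-(\phi_*(-\infty),0)$ in the $H^1\times L^2$ distance.
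\end{prop}

\begin{proof}
By Proposition \ref{speed}, the zeros and the mass of $a$ in $\{|\la|<r\}$ belong to $c_-$, and those in $\{|\la|>r\}$ belong to $c_+$. By Proposition \ref{ends}, the atoms at $\pm r$ are shared equally between $c_-$ and $c_+$. At a zero $\la_0=re^{i\al}$, formula \eqref{oncircle} gives
\[
X_{l,n}=t_n^{\,2l+1-\nu-\ga\ell\sin\al}.
\]
By Proposition \ref{pade}, the numbers $\nu_-$, $\nu_*$, $\nu_+$ count the indices $l$ for which this exponent is negative, zero and positive, respectively. Since elements of $\cS$ are determined by their zeros and mass, $c_\pm$ do not depend on the sequence. Moreover, $a_*$ is the Blaschke product with simple zeros $Z(v,\ell)$, and \eqref{bstar} becomes
\be\label{phases}
b_*(\la_0)=b_{v,\ell}(\la_0)\lim_{n\to\infty}e^{-i\tilde t_n\cos\al},\qquad\la_0\in Z(v,\ell).
\ee

Along the curve, $\tilde t$ takes all large values. By Dirichlet's simultaneous approximation theorem and a diagonal argument, there is a limiting sequence for which all the limits in \eqref{phases} equal $1$. Its limit state, once normalized, is the required cluster.

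Now take any limiting sequence on the curve. By \eqref{Svl},
\[
\vec S_{v,\ell}(t_n,x_n+\cdot)=\vec\Sigma_{v,\ell}(s_n,vs_n+\cdot),\qquad s_n:=t_n-\ga^2v\ell\log t_n=\ga\tilde t_n .
\]
This cluster has norming constants $b_{v,\ell}\,e^{-i\tilde t_n\cos\al}$, which tend to $b_*$ by \eqref{phases}. We conclude by Lemma \ref{clusters}(d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2b}]
\textbf{Step 1. The series.} An eigenvalue of order $\nu$ belongs to exactly $\nu$ sets $Z(v,\ell)$. Lemma \ref{clusters}(a), together with \eqref{zeros} for $a$ and $\hat a$, gives $\sum E[\vec\Sigma_{v,\ell}]\le E[\vec\phi]$. By Lemma \ref{clusters}(c), the series converges as stated. Set
\[
\vec{\mathcal R}:=\vec\phi-\sum\vec S_{v,\ell}.
\]

\medskip
\textbf{Step 2. Local limits of the remainder.} Let $t_n\to+\infty$ and $x_n\in\R$. We claim that a subsequence of $\vec{\mathcal R}(t_n,x_n+\cdot)$ converges to a vacuum in $H^1_{loc}\times L^2_{loc}$.

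We may assume that the sequence is limiting, and that $x_n-vt_n-\ell\log t_n$ converges in $[-\infty,+\infty]$ whenever $Z(v,\ell)\neq\emptyset$. At most one of these limits is finite. If the limit is infinite, then $\vec S_{v,\ell}(t_n,x_n+\cdot)$ tends locally to a vacuum, by Remark \ref{almost}. By uniform convergence, so does the sum of all such terms.

If one limit is finite, the claim follows from Proposition \ref{curve}. If none is finite, we must check that $\vec\phi_*$ is a vacuum. Otherwise the sequence has speed $v\in(-1,1)$, and $a_*$ has a zero $\la_0\in\Gamma_v$. By Proposition \ref{pade}, $X_{\nu_-,n}$ has a finite positive limit. By \eqref{oncircle}, this says that $x_n-vt_n-\ell\log t_n$ has a finite limit for a pair attached to $\la_0$, a contradiction.

\medskip
\textbf{Step 3. Conclusion.} By Step 2, $\sup_x\operatorname{dist}(\mathcal R(t,x),2\pi\mathbb Z)\to0$. The function $\mathcal R(t,\cdot)$ is continuous and vanishes at $-\infty$, so $\|\mathcal R(t)\|_{L^\infty}\to0$. Hence the vacuum in Step 2 is always zero, and \eqref{resolution} follows.
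\end{proof}

\section{Final states of the SG kink: Theorem \ref{MT1} revisited}\label{S7}

\subsection{B\"acklund coordinates}
A state $\vec\phi$ is a B\"acklund transform of $\vec y=(y,y_t)$ with parameter $r>0$ if
\be\label{BT}
\begin{aligned}
\phi_x-y_t&=\frac1r\sin\frac{\phi+y}2+r\sin\frac{\phi-y}2,\\
\phi_t-y_x&=\frac1r\sin\frac{\phi+y}2-r\sin\frac{\phi-y}2 .
\end{aligned}
\ee
Kinks of speed $\beta$ are transforms of zero with $r=r(\beta)$. The following lemma is essentially known. Its first part is the method of \cite{HW,MP,AMP}, and its second part is the Darboux transformation.

\begin{lem}\label{chart}
The relation \eqref{BT} defines a $C^1$ diffeomorphism $\vec\phi\mapsto(\vec y,r,\phi|_{x=0})$ from a neighborhood of $(Q,0)$ in $(Q,0)+H^1\times L^2$ onto a neighborhood of $(0,1,\pi)$ in $(H^1\times L^2)\times\R^2$. If $a_y$ is the function $a$ of $\vec y$, then
\be\label{darboux}
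a(\la)=\frac{\la-ir}{\la+ir}\,a_y(\la).
\ee
Moreover, $|b(ir)-1|\lesssim\|\vec\phi-(Q,0)\|_{H^1\times L^2}$. The kink $Q(t,x;\beta,\rho)$ is the cluster with the single eigenvalue $ir(\beta)$ and norming constant $e^{\ga\rho}$.
\end{lem}

\begin{proof}
Write $\vec\phi=(Q+u,s)$ and $r=1+\delta$. The system \eqref{BT} is a $C^1$ equation with values in $L^2\times L^2$. Its linearization at the origin is
\[
u_x+u\tanh x=y_t,\qquad -y_x+y\tanh x+2\delta\sech x=-s .
\]
The operator $\partial_x+\tanh x:H^1\to L^2$ is onto, with kernel spanned by $\sech x$. The operator $-\partial_x+\tanh x$ is injective, with range $(\sech x)^\perp$. By the Implicit Function Theorem, $(u,s)$ determines $(\vec y,\delta)$, and $(\vec y,\delta,u(0))$ determines $(u,s)$. This is the first claim.

Let $\chi:=(\phi-y)/2$ and $\mathcal D:=\la+irN(\chi)$. Consider the identity
\[
\mathcal D_x=U[\vec\phi]\,\mathcal D-\mathcal D\,U[-\vec y\,].
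\]
The terms in $\la^2$ and $\la^{-1}$ cancel. The terms in $\la$ give the difference of the two equations \eqref{BT}, and the constant terms give their sum. So the identity holds. Since $\chi$ goes from $0$ to $\pi$, we obtain
\[
m_\pm[\vec\phi]=(\la+ir)^{-1}\,\mathcal D\,m_\pm[-\vec y\,].
\]
Conjugation by $N(0)$ shows that $\vec y$ and $-\vec y$ have the same $a$. As $\det\mathcal D=\la^2+r^2$, \eqref{darboux} follows.

At $x=0$ and $\la=ir$, both vectors $m_\pm[\vec\phi]$ equal $\frac12(1,1)$, up to an error $O(\|\vec y\|_{H^1\times L^2}+|\phi(0)-\pi|)$, by \eqref{tails}. This proves the estimate on $b$. It also gives $b=1$ for a kink centered at the origin, and other centers are handled by \eqref{oncircle}.
\end{proof}

\subsection{Precise statement}

\begin{thm}[Final states near the kink]\label{MT1b}
There is $\eta_0>0$ with the following property. Let $\vec\phi$ be a solution with $\eta:=\|\vec\phi(0)-(Q,0)\|_{H^1\times L^2}<\eta_0$. Then $a$ has exactly one zero in $\{|\la-i|\le\frac12\}$. It is simple and equals $ir(\beta)$, with $|\beta|\lesssim\eta$. Moreover:
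\begin{enumerate}
\item The convergence \eqref{conv} holds for a cluster $\vec W$ of speed $\beta$, whose eigenvalues are the zeros of odd order of $a$ on $\Gamma_\beta$. Every shift in \eqref{orbital} satisfies $\rho(t)=\beta t+O(1)$ as $t\to+\infty$.
\smallskip
\item Exactly one of the following cases occurs.
\begin{enumerate}
\item[(a)] The point $ir(\beta)$ is the only zero of odd order on $\Gamma_\beta$. Then $W(t,x)=Q(t,x;\beta,\bar\rho)$ for a constant $\bar\rho$, and $|\bar\rho|\lesssim\eta$.
\item[(b)] There is another such zero. Then no sequence $\vec\phi(t_n,x_n+\cdot)$ with $t_n\to+\infty$ converges locally to a kink of any speed.
\end{enumerate}
\smallskip
\item In the coordinates of Lemma \ref{chart}, for each fixed $\vec y$ and $\phi|_{x=0}$, case \emph{(a)} holds for all but countably many $r$. The data in case \emph{(a)} contain a dense $G_\delta$ subset of $\{\eta<\eta_0\}$, and the data in case \emph{(b)} are dense in this ball.
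\end{enumerate}
\end{thm}

\begin{rem}[The manifold of \cite{AMP}]
In the coordinates of Lemma \ref{chart}, $\mathcal M_{\eta,0}$ is given by $r=1$, $\phi|_{x=0}=\pi$ and $\vec y=(y_0,0)$ with $y_0$ odd. Thus $\beta=0$, and the shift is bounded by (1). More generally, let $r=1$ and let $\vec y$ be any small odd state. The solution issued from $\vec y$ tends to zero in $H^1\times L^2$ on bounded intervals \cite{KMM2}. By Proposition \ref{curve}, $a_y$ has no zero of odd order on $\Gamma_0$, so case (a) holds. The convergence of the shift, conjectured in \cite{AMP} under a further condition on the data, therefore needs no such condition.
\end{rem}

\begin{rem}[The final position]
By \eqref{finalb}, in case (a) one has $e^{\ga\bar\rho}=b(ir)\,|a_>(ir)/a_<(ir)|$. Here $r=r(\beta)$, and $a_>$ and $a_<$ collect the zeros and the mass of $a$ in $\{|\la|>r\}$ and $\{|\la|<r\}$, respectively.
\end{rem}

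There is also an explicit sufficient condition for convergence on the whole line. It covers the small perturbations in $H^{1,s}\times L^{2,s}$, $s>\frac12$, considered in \cite{CLL,KY}, and it does not require small energy.

\begin{cor}\label{L1}
Let $\vec\phi(0)=(Q+u_0,s_0)$ with $(u_0,s_0)\in H^1\times L^2$ and
\[
\|u_0\|_{L^1}+\|u_0'\|_{L^1}+\|s_0\|_{L^1}<4 .
\]
Then there are $\beta$ and $\bar\rho$ such that $\|\vec\phi(t)-(Q,\partial_tQ)(t,\cdot\,;\beta,\bar\rho)\|_{\ul}\to0$ as $t\to+\infty$.
\end{cor}

\subsection{Proof of Theorem \ref{MT1b}}
By Lemma \ref{chart}, $\|\vec y\|_{H^1\times L^2}+|r-1|\lesssim\eta$. By \eqref{tails}, $a_y=1+O(\eta)$ on $\{|\la-i|\le\frac12\}$. The first assertion follows from \eqref{darboux}, with $\beta$ defined by $r(\beta)=r$.

\medskip
\textbf{Step 1. Convergence.} Let $\vec W:=\vec\Sigma_{\beta,0}$, and consider a limiting sequence $(t_n,\beta t_n)$. Its limit $\vec\phi_*$ has the eigenvalue $ir$, so $E[\vec\phi_*]\ge8$ by Lemma \ref{clusters}(a). If $|\rho(t_n)-\beta t_n|\to\infty$, then \eqref{orbital} would give $E[\vec\phi_*]\lesssim\eta^2$. Hence $\rho(t)-\beta t$ is bounded for large $t$.

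By \eqref{orbital} again, $\vec\phi_*$ differs from a translate of $(Q,0)$ by an element of $H^1\times L^2$, so it is normalized. Proposition \ref{curve} now gives \eqref{conv}.

\medskip
\textbf{Step 2. The alternative.} By \eqref{product}, \eqref{zeros} and \eqref{darboux},
\[
\cE(c_-)+\cE(c_+)=\cE(a)-\cE(a_*)\le\cE(a)-8r=\cE(a_y)\lesssim\eta^2 .
\]
So \eqref{julia} gives $c_\pm(ir)=1+O(\eta^2)$. By \eqref{finalb} and Lemma \ref{chart}, the norming constant of $W$ at $ir$ is the real number
\[
b(ir)\,c_+(ir)/c_-(ir)=1+O(\eta).
\]
In case (a), Lemmas \ref{clusters}(b) and \ref{chart} identify $W$ as a kink with $|\bar\rho|\lesssim\eta$.

Conversely, suppose that $\vec\phi(t_n,x_n+\cdot)$ converges locally to a kink. By \eqref{orbital}, $x_n-\rho(t_n)$ is bounded, and by Step 1 so is $x_n-\beta t_n$. By Proposition \ref{curve}, the set of eigenvalues of this kink is $Z(\beta,0)$. A kink has only one eigenvalue, so we are in case (a).

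\medskip
\textbf{Step 3. Case (a) is generic.} By \eqref{darboux}, case (a) holds whenever $a_y$ has no zero of modulus $r$. For fixed $\vec y$, this excludes countably many $r$, so the condition holds on a dense set. It defines a $G_\delta$ set, because the nonvanishing of $a_y$ on each arc $\{re^{i\al}:\frac1n\le\al\le\pi-\frac1n\}$ is an open condition on $(\vec y,r)$.

\medskip
\textbf{Step 4. Case (b) is dense.} Given $(\vec y,r)$, approximate $\vec y$ by a compactly supported $\vec y_1$. Choose $\la_0=re^{i\al}$ with $\al>0$ small and $a_{y_1}(\la_0)\ne0$. A breather with eigenvalues $\{\la_0,-\bar\la_0\}$ has energy $O(\al)$, so it is small in $H^1\times L^2$. Let $\vec y_2$ be a compactly supported approximation of it.

Across a vacuum interval of length $R$, the matrix $M$ from the proof of Lemma \ref{jost} is $\operatorname{diag}(1,e^{2ikR})$. Hence the function $a$ of $\vec y_1+\vec y_2(\cdot-R)$ tends to $a_{y_1}a_{y_2}$ as $R\to\infty$. By Hurwitz's theorem, it has a simple zero $\la_1$, as close to $\la_0$ as we wish. The data with coordinates $(\vec y_1+\vec y_2(\cdot-R),|\la_1|,\phi|_{x=0})$ are in case (b), and they are arbitrarily close to the given ones. \qed

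\subsection{Proof of Corollary \ref{L1}}
We have $a=\lim_{R\to\infty}M(R,-R)_{11}$, and the matrices $M$ are contractions. Compare $\vec\phi(0)$ with $(Q,0)$ by Duhamel's formula. For $|\la|\ge1$,
\[
\Big|a(\la)-\frac{\la-i}{\la+i}\Big|\le\int_\R\big\|U[\vec\phi(0)]-U[(Q,0)]\big\|\le\frac14\big(\|u_0\|_{L^1}+\|u_0'\|_{L^1}+\|s_0\|_{L^1}\big)<1 .
\]
By Lemma \ref{jost}(c), the same bound holds for $|\la|\le1$. Apply Rouch\'e's theorem on the discs $\{|\frac{\la-i}{\la+i}|<\varrho\}$, with $\varrho\uparrow1$. It shows that $a$ has exactly one zero, which is simple and, by symmetry, imaginary. So the series in \eqref{resolution} reduces to one kink or antikink. It is a kink because $\phi(t,+\infty)=2\pi$. \qed

\appendix

\section{Proof of Proposition \ref{slow}}\label{AppA}

Fix a small $\ve>0$. For each $n$, choose $n$ distinct angles $\al\in(0,\frac\pi2)$ with $\ve/n\le\sin\al\le2\ve/n$. Let $\vec\Sigma_n$ be the cluster of speed zero with eigenvalues $e^{i\al}$, $-e^{-i\al}$ and all norming constants equal to $1$. Its energy is at most $32\ve$.

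Apply Lemma \ref{split}, and let $\vec\Sigma_*$ be the limit state and $A:=\lim a_n=c_-a_*c_+$. By \eqref{fact}, for some $\sigma\in[2\ve,4\ve]$,
\[
-\log|A(\la)|=\sigma\Big(\frac{\ima\la}{|\la-1|^2}+\frac{\ima\la}{|\la+1|^2}\Big).
\]
Thus $a_*$ has no zeros, its mass is carried by $\{\pm1\}$, and $\inf|A|=0$.

\medskip

We claim that $\vec\Sigma_*$ is not a vacuum. The function $m_-^n(0)-m_+^n(0)$ is bounded by $2$ and vanishes at the zeros of the Blaschke product $a_n$. It is therefore bounded by $2|a_n|$. In the limit,
\[
|c_-m_-^*(0)-c_+m_+^*(0)|\le2|A|.
\]
For a vacuum we would have $m_-^*=e_1$, $m_+^*=e_2$ and $a_*=1$. Then $|c_\pm|\le2|A|$, and $|A|=|c_-c_+|\le4|A|^2$. This gives $|A|\ge\frac14$, a contradiction.

\medskip

Let $\vec\phi$ be the normalized solution generated by $\vec\Sigma_*$. Then $0<E[\vec\phi]\le32\ve$. It has no eigenvalues, so $\|\vec\phi(t)\|_{\ul}\to0$ by Theorem \ref{MT2b}.

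Let $0<v<1$, and consider the factorization \eqref{product} for this solution along a limiting sequence $(t_n,vt_n)$. All the mass lies in $\{|\la|<r(v)\}$. By Proposition \ref{speed}, the middle and right factors equal $1$. By Lemma \ref{split}, the energy in $\{x>vt_n\}$ tends to zero. The region $\{x<-vt_n\}$ is treated in the same way. Since every sequence of times has a subsequence of this kind, the proof is complete. \qed

\end{document}
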